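\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{convention*}{Convention}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\cO{\mathcal O}
\def\cD{\mathcal D}
\def\la{\lambda}
\def\La{\Lambda}
\def\si{\sigma}
\def\ga{\gamma}
\def\ep{\varepsilon}
\def\p{\partial}
\def\jx{\langle\xi\rangle}
\renewcommand{\Im}{\operatorname{Im}}

\title[The exact Gevrey index and Levi conditions]
{The exact Gevrey index and Levi conditions for hyperbolic operators
with time-dependent principal part}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

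\begin{abstract}
We determine the Gevrey threshold of every scalar weakly hyperbolic operator whose coefficients are $C^\infty$-functions of time. It is given by one inequality between the operator and its principal symbol, with no restriction on the order, the space dimension, or the multiplicities of the roots. If the principal part is analytic in time, the limiting case of this inequality is necessary and sufficient for $C^\infty$ well-posedness, for arbitrary smooth lower order terms depending on time and space.
\end{abstract}

\maketitle

\section{Introduction}

The Lipschitz continuity of the roots of hyperbolic polynomials, due to Bronshtein \cite{Br79} and reproved with explicit bounds by Parusi\'nski and Rainer \cite{PR}, has its origin in the Cauchy problem. Bronshtein \cite{Br80} used it to show that an operator with real characteristic roots of multiplicity at most $k$ is well posed in the Gevrey classes of order $s<k/(k-1)$, whatever its lower order terms are. This bound is attained by the worst operators. It leaves open what the threshold of a \emph{given} operator is, and which lower order terms make the problem well posed in $C^\infty$. The second question is the problem of Levi conditions.

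For constant coefficients, G\aa rding \cite{Ga} and Svensson \cite{Sv} showed that $C^\infty$ well-posedness holds precisely if the operator is weaker than its principal part. Dunn \cite{Du} and Wakabayashi \cite{W80} extended this to variable lower order terms. For constant multiplicities see Flaschka and Strang \cite{FS}, and for general necessary conditions see Ivrii and Petkov \cite{IP}. Nishitani \cite{Ni} settled the case of analytic second order operators in two variables.

If the principal part depends on time, then its roots cross, branch, and oscillate. Following Ivrii \cite{Iv} and Colombini, Jannelli, and Spagnolo \cite{CJS}, many sufficient conditions have been found, in higher order usually under a separation hypothesis on the roots; see \cite{CO}, \cite{KS}, \cite{GR}. The closest results to ours are those of Wakabayashi on principal parts analytic in time. For second order operators he gave a sufficient condition for $C^\infty$ well-posedness which is also necessary if the space dimension is at most two or the principal coefficients are semialgebraic \cite{W10}. He went on to treat double and triple characteristics, in the former case also with space-dependent lower order terms \cite{W15}, \cite{W20}, \cite{W3}.

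In this paper we treat arbitrary order, dimension, and multiplicities. We attach a number $\si(P)$ to the operator $P$ by testing it on exponentials with polynomial phases. If the coefficients are $C^\infty$-functions of time, then the Gevrey threshold is exactly $1/\si(P)$; see Theorem~\ref{thm:G}. Nothing is assumed about the way in which the roots meet. If the principal part is analytic in time, we characterize $C^\infty$ well-posedness for all smooth lower order terms, including those which depend on the space variables; see Theorem~\ref{thm:C}. In particular, the space variables may then be frozen.

The upper bounds rest on the fact that the roots, although only Lipschitz, are very well approximated by piecewise polynomials. We obtain this by Yomdin's method \cite{Yo}, and combine it with energies of Peyser's type \cite{Pe}. For the lower bounds we apply a Newton polygon argument, as in \cite{Sv}, to data which violate the test as strongly as possible. We then carry the induction of \cite{PR}, by Tschirnhausen transformation and splitting, over to differential operators. Space-dependent terms are absorbed by a weight that is Lipschitz in the frequency.

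The regularity assumptions cannot simply be dropped. The operator $D_t^2-a(t)D_x^2$, $a\ge0$, always satisfies our strongest condition $(L_0)$. But it can be ill posed in $C^\infty$ if $a$ is merely smooth \cite{CS}, and in Gevrey classes if $a$ is merely $C^k$ \cite{CJS}. We do not decide what happens at a finite threshold $s=1/\si(P)$.

\begin{convention*}
The letter $C$ stands for constants that may depend on the operator and on fixed auxiliary parameters such as $N$ and $\ep$. We write $f\asymp g$ if $C^{-1}f\le g\le Cf$. We set $D=-i\p$, $\jx=2+|\xi|$, and $\|g\|_I=\sup_I|g|$. Intervals $I$ are compact and of positive length $|I|$. For polynomials of bounded degree we freely use Markov's inequality $\|g'\|_I\le C|I|^{-1}\|g\|_I$ and the resulting bounds for the coefficients.
\end{convention*}

\section{The Gevrey index and the Levi condition}

Consider on $[0,1]\times\R^n$ an operator
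\[
P=D_t^m+\sum_{j<m,\ j+|\alpha|\le m}a_{j\alpha}(t,x)D_t^jD_x^\alpha
\]
whose coefficients are smooth, complex valued, and bounded together with each of their derivatives. We always assume that the principal symbol is independent of $x$ and \emph{hyperbolic}, that is,
\[
p(t,\tau,\xi)=\prod_{j=1}^m(\tau-\la_j(t,\xi)),\quad t\in[0,1],\ \xi\in\R^n,
\]
with real roots $\la_1\le\dots\le\la_m$. By \cite[Theorem 2.2]{PR}, the ordered roots of a family of monic hyperbolic polynomials of degree $m$ are locally Lipschitz, with a constant bounded in terms of the $C^{m-1,1}$-norms of the coefficients. Applied in $\xi$, and combined with homogeneity, this gives
\begin{equation}\label{eq:lip}
|\la_j(t,\xi)-\la_j(t,\zeta)|\le C|\xi-\zeta|.
\end{equation}
For real $\tau$ and $r>0$ we also have, by the product rule and Taylor's formula,
\begin{equation}\label{eq:size}
|p(t,\tau+ir,\xi)|\asymp\prod_{j=1}^m(|\tau-\la_j(t,\xi)|+r)
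\asymp\sum_{j=0}^m|\p_\tau^jp(t,\tau,\xi)|\,r^j .
\end{equation}

For a real function $\psi(t)$ let
\[
P^\psi(t,x,\tau,\xi):=P(t,x,D_t+\psi(t)+\tau,\xi)\,1 .
\]
This is the full symbol of $e^{-i\phi}Pe^{i\phi}$, where $\phi'=\psi$. Set
\[
\Pi(I,\psi,\xi,r):=\sup_{t\in I}|p(t,\psi(t)+ir,\xi)|.
\]
This quantity increases with $r$. By \eqref{eq:lip} and \eqref{eq:size}, it changes by a bounded factor if $\psi$ and $\xi$ change by $O(r)$.

\begin{definition}
Let $\si\ge0$. We say that $P$ satisfies $(L_\si)$ if for each $N$ there is $C_N$ such that
\[
|P^\psi(t,x,0,\xi)|\le C_N\,\Pi\big(I,\psi,\xi,\jx^\si/|I|\big)
\]
for all intervals $I\subseteq[0,1]$, all $t\in I$ and $x,\xi\in\R^n$, and all real polynomials $\psi$ of degree at most $N$. We put
$\si(P):=\inf\{\si\ge0:(L_\si)\text{ holds}\}$.
\end{definition}

Markov's inequality shows that $(L_1)$ always holds, so $0\le\si(P)\le1$. For constant coefficients, constant $\psi$, and $I=[0,1]$, the inequality in $(L_0)$ is the G\aa rding--Svensson condition $|P(\tau,\xi)|\le C|p(\tau+i,\xi)|$.

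Suppose first that $P$ is independent of $x$. For $s>1$ let $G^s$ be the Fr\'echet space of all $g$ with $e^{a|\xi|^{1/s}}\hat g\in L^2(\R^n)$ for every $a$. We call $P$ \emph{well posed in $G^s$} if $Pu=f$ has a solution $u\in C^m([0,1],G^s)$ for all $f\in C([0,1],G^s)$ and all Cauchy data in $G^s$ at $t=0$. Uniqueness is automatic. Let $E(t,t',\xi)$ be the fundamental matrix of $P(t,D_t,\xi)v=0$, acting on $(v,\dots,D_t^{m-1}v)$, and let
\[
M(\xi):=\sup_{0\le t'\le t\le1}\|E(t,t',\xi)\|.
\]

\begin{theorem}[The Gevrey index]\label{thm:G}
If the coefficients of $P$ are $C^\infty$-functions of $t$ alone, then
\begin{equation}\label{eq:growth}
\limsup_{|\xi|\to\infty}\frac{\log\log(3+M(\xi))}{\log|\xi|}=\si(P).
\end{equation}
The operator $P$ is well posed in $G^s$ for $1<s<1/\si(P)$, and it is not well posed in $G^s$ for $s>1/\si(P)$.
\end{theorem}

In the simplest case the index can be written down as follows.

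\begin{corollary}
Let $a,b\in C^\infty([0,1])$ and $a\ge0$. The Gevrey threshold of $D_t^2-a(t)D_x^2+b(t)D_x$ is the supremum of $2$ and of all $s>2$ for which there is $C_s$ with
\begin{equation}\label{eq:second}
|I|^s\,\|b\|_I^{s-1}\le C_s\,\|a\|_I^{s/2-1}\quad\text{for all intervals }I\subseteq[0,1].
\end{equation}
\end{corollary}

\begin{proof}
Let $r=\jx^{1/s}/|I|$ and $A=\|a\|_I$. We have $\Pi\ge C^{-1}r(\|\psi\|_I+\sqrt A\,|\xi|+r)$ and $P^\psi(t,0,\xi)=p(t,\psi,\xi)-i\psi'+b\xi$. So $(L_{1/s})$ says that $\|b\|_I|\xi|\le C\Pi$. This is true for $s=2$. Let $s>2$. Then \eqref{eq:second} gives
\[
\|b\|_I|\xi|\le C\big(r\sqrt A\,|\xi|\big)^{\frac{s-2}{s-1}}(r^2)^{\frac1{s-1}}\le C\Pi .
\]
For the converse take $\psi=0$ and $\xi=(\sqrt A\,|I|)^{-s/(s-1)}$, or let $\xi\to\infty$ if $A=0$.
\end{proof}

For $a=t^{2k}$ and $b=t^l$, $l<k-1$, this is Ivrii's index $(2k-l)/(k-l-1)$; see \cite{Iv}.

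Next we let the lower order terms depend on $x$. We call $P$ \emph{well posed in $H^\infty$}, where $H^\infty=\bigcap_kH^k(\R^n)$, if $Pu=f$ has a solution $u\in C^\infty([0,1],H^\infty)$ for all $f$ in this space and all Cauchy data in $H^\infty$ at $t=0$, and if solutions are unique on each interval $[0,t_0]$. We write $P_{[x]}$ for the operator obtained by freezing the space variable of the coefficients at $x$.

Suppose that the coefficients of $p$ are real analytic on $[0,1]$. Fix $0<\rho_0\le1/2$ so that they are holomorphic near $\Omega=\{t\in\C:\operatorname{dist}(t,[0,1])\le\rho_0\}$. Let $Z(\xi)$ be the finite set of $t\in\Omega$ at which the number of distinct roots of $p(t,\cdot,\xi)$ is less than its maximum over $\Omega$, and set
\[
\rho(t,\xi):=\min\{\rho_0,\operatorname{dist}(t,Z(\xi))\}.
\]
A \emph{word} $J=(j_1,\dots,j_k)$ is a possibly empty sequence of distinct elements of $\{1,\dots,m\}$. We write $|J|=k$ and $X_J=X_{j_1}\cdots X_{j_k}$.

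\begin{theorem}[The Levi condition]\label{thm:C}
Let the coefficients of $p$ be real analytic in $t$, and let the lower order terms of $P$ be smooth in $(t,x)$ as above. The following are equivalent.
\begin{enumerate}
\item $P$ is well posed in $H^\infty$.
\item $P$ satisfies $(L_0)$.
\item There is $C$ such that, with $X_j=D_t-\la_j(t,\xi)$, for all $x,\xi$ and $t\in[0,1]\setminus Z(\xi)$,
\[
P(t,x,D_t,\xi)=X_1\cdots X_m+\sum_{|J|<m}c_J(t,x,\xi)X_J,\qquad
|c_J|\le C\rho(t,\xi)^{|J|-m}.
\]
\item Each $P_{[x]}$ is well posed in $H^\infty$.
\item Each $P_{[x]}$ is well posed in all Gevrey classes, that is, $\si(P_{[x]})=0$.
\end{enumerate}
\end{theorem}

No regularity of the $c_J$ is required in (3). By (2), the lower order terms that are admissible for a given $p$, if there are any, form an affine space.

\section{Preliminaries}

\subsection{The energy of a system of approximate roots}\label{ss:energy}

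Let $\mu_1,\dots,\mu_m$ be real smooth functions of $t$, let $r>0$, and put $d_{ij}=|\mu_i-\mu_j|$. We assume that, at the points under consideration,
\begin{equation}\label{eq:frame}
|(\mu_i-\mu_j)^{(k)}|\le C_0\,r^k(d_{ij}+r),\quad 1\le k\le m.
\end{equation}
Set $X_j=D_t-\mu_j$ and $\pi_j=\prod_{i=1}^m(d_{ij}+r)$. For a function $v(t)$ and an ordinary differential operator $Q$ of order at most $m$ we define the functions of $t$
\[
e(v):=\sum_{|J|<m}r^{m-1-|J|}|X_Jv|,\qquad
[Q]:=\max_j\sup_{-r\le\tau\le r}\frac{|Q^{\mu_j}(t,\tau)|}{\pi_j}.
\]
Note that $[Q]$ involves no derivatives of the coefficients of $Q$.

\begin{lemma}\label{lem:energy}
With constants depending only on $m$ and $C_0$ we have:
\begin{enumerate}
\item $[X_J]\le Cr^{|J|-m}$ for each word $J$.
\item If $Q$ has order less than $m$, then $|Qv|\le C[Q]\,r\,e(v)$.
\item If $Q$ is monic of order $m$ and \eqref{eq:frame} holds on an interval, then almost everywhere on it $e(v)'\le C(1+[Q])\,r\,e(v)+C|Qv|$.
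\end{enumerate}
\end{lemma}

\begin{proof}
Fix $t_0$ and let $\phi_j=\int_{t_0}^t\mu_j$. We have $X_i(e^{i\phi_j}g)=e^{i\phi_j}(D_t+\mu_j-\mu_i)g$. If $|g^{(k)}(t_0)|\le r^k$ for all $k$, then \eqref{eq:frame} yields, at $t_0$,
\begin{equation}\label{eq:word}
|X_J(e^{i\phi_j}g)|\le C\prod_{i\in J}(d_{ij}+r).
\end{equation}
The choice $g=e^{i\tau(t-t_0)}$ proves (1).

For (2) let $L\ge2$ be a large constant. For some $0\le h\le m^2$ no $d_{ij}(t_0)$ lies in $(L^hr,L^{h+1}r]$. Replacing $r$ by $L^hr$ preserves \eqref{eq:frame} and changes $[Q]$ and $re(v)$ by factors bounded in terms of $m$ and $L$. So we may assume that $h=0$. Then $d_{ij}(t_0)\le r$ is an equivalence relation, and $d_{ij}(t_0)>Lr$ for inequivalent indices. For each class $S$ choose $j\in S$. For $0\le k<|S|$ choose a word $J$ that consists of $k$ elements of $S$ followed by all indices outside $S$, and put
\[
v_{Sk}:=\frac{e^{i\phi_j}\,(ir(t-t_0))^k}{k!\,\pi_j(t_0)},\qquad
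\ell_{Sk}(v):=r^{m-|J|}X_Jv(t_0).
\]
At $t_0$ we have $|\ell_{Sk}(v)|\le re(v)$ and
$|Qv_{Sk}|=r^k|\p_\tau^kQ^{\mu_j}(t_0,0)|/(k!\,\pi_j)\le C[Q]$.

Consider the $m\times m$ matrix $(\ell_{Sk}(v_{S'k'}))$. By \eqref{eq:word} its entries are bounded independently of $L$. They are $O(1/L)$ if $S\ne S'$, because $J$ omits an element of $S$. Let $S=S'$. Replacing $\prod_{i\notin S}(D_t+\mu_j-\mu_i)$ by the function $\prod_{i\notin S}(\mu_j-\mu_i)$ changes the entry by $O(1/L)$. After this replacement the entry vanishes if $k<k'$, and it has modulus at least $2^{-m}$ if $k=k'$. Hence, for large $L$, the matrix has a bounded inverse. So the $(m-1)$-jet of $v$ at $t_0$ is a combination of the jets of the $v_{Sk}$ with coefficients bounded by $Cre(v)$. This proves (2).

Since $\mu_j$ is real, $|X_Jv|'\le|X_jX_Jv|$. We use this with some $j\notin J$. If $|J|=m-1$, we apply (1) and (2) to $Q-X_jX_J$. This gives (3).
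\end{proof}

\subsection{Roots in analytic families}

We need a classical consequence of Montel's theorem.

\begin{lemma}\label{lem:montel}
Let $f$ be holomorphic in the unit disk, and either constant or such that it takes each value at most $\nu$ times. Suppose that $f$ has no zeros and $f(0)=1$, or that $|f|\le1$ on $[0,1/2]$. Then $|f(t)|\le C(\nu)$ for $|t|\le1/2$.
\end{lemma}

\begin{proof}
Suppose that the maxima of a sequence of such functions on $|t|\le1/2$ tend to infinity. We may assume that their preimages of $0$ and $1$ converge to a finite set. Outside this set a subsequence converges locally uniformly to a holomorphic function or to $\infty$. The first case contradicts the maximum principle. The second contradicts the maximum principle for $1/f$, respectively the bound on $[0,1/2]$.
\end{proof}

Let $\Omega\subseteq\C$ be compact and convex with nonempty interior. Let $V$ be a finite dimensional space of functions holomorphic near $\Omega$. For a monic polynomial $q(t,\tau)$ of degree $m$ in $\tau$ with coefficients in $V$, let $Z(q)\subseteq\Omega$ be the set where the number of distinct roots is not maximal. On a disk in $\Omega\setminus Z(q)$ the roots are holomorphic, and any two of them agree everywhere or nowhere.

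\begin{lemma}\label{lem:analytic}
There is $\nu=\nu(V,\Omega,m)$ with the following properties.
\begin{enumerate}
\item $Z(q)$ has at most $\nu$ points.
\item On a disk in $\Omega\setminus(Z(q)\cup Z(\tilde q))$, the difference of a root of $q$ and a root of $\tilde q$ is constant or takes each value at most $\nu$ times.
\item If the open disk with center $t$ and radius $\rho$ lies in $\Omega\setminus Z(q)$, then the difference $f$ of two roots of $q$ satisfies $|f|\le C|f(t)|$ on the disk of radius $\rho/2$. Hence $|f^{(k)}(t)|\le C_k\rho^{-k}|f(t)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau_i$ and $\tilde\tau_j$ be the roots of $q$ and $\tilde q$. The coefficients of $R(t,c)=\prod_{i,j}(c-\tau_i+\tilde\tau_j)$, as a polynomial in $c$, lie in a fixed finite dimensional space of holomorphic functions. By compactness of its unit sphere and Hurwitz's theorem, the nonzero elements of this space have at most $\nu$ zeros in $\Omega$, for some $\nu$. If $\tilde q=q$, then $Z(q)$ is the zero set of the lowest coefficient that does not vanish identically. This gives (1). Since $R(\cdot,c)\equiv0$ for only finitely many $c$, the open mapping theorem gives (2). Now (3) follows from Lemma~\ref{lem:montel}.
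\end{proof}

\subsection{Shrinking}

We shall consider objects that depend on a parameter $\La$ running through a sequence which tends to infinity. This dependence is not displayed. For functions $g$ on intervals $I$, and $a\in\R$, we write $g\in\cO(a)$ if
\[
|I|^k\|g^{(k)}\|_I\le\La^{a+o(1)}\quad\text{for each }k\ge0 .
\]
If $g$ also depends on $x\in\R^n$, we require this of each $\p_x^\alpha g$, uniformly in $x$.

By \emph{shrinking} we mean passing to a subsequence and to subintervals of length $\La^{o(1)}|I|$. We call $g(t)$ \emph{settled with exponent $a\in\R$} if $g=c\,(1+o(1))$ uniformly on $I$, where $c$ is independent of $t$ and $|c|=\La^{a+o(1)}$. It is settled with exponent $-\infty$ if $\|g\|_I=O(\La^{-A})$ for all $A$. All these properties persist under shrinking.

\begin{lemma}\label{lem:shrink}
Let $g\in\cO(A)$ for some $A$.
\begin{enumerate}
\item If $\sup|g|\le\La^{a+o(1)}$, then $g\in\cO(a)$.
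\item If $g$ is independent of $x$, then it is settled after shrinking. If $\|g\|_I=\La^{a+o(1)}$, the exponent can be taken to be $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale $I$ to $[0,1]$. Then (1) follows from the interpolation inequality $\|g\|_{C^k}\le C\|g\|_{C^0}^{1-k/N}\|g\|_{C^N}^{k/N}$ with $N$ large. For (2) we may assume that $\log\|g\|_I/\log\La$ tends to some $a\in[-\infty,A]$. If $a$ is finite, then $\|g'\|_I\le\La^{o(1)}\|g\|_I$ by (1), and we shrink to a point where $|g|$ is maximal.
\end{proof}

\subsection{Tschirnhausen transformation and splitting}

The next proof follows the induction in \cite{PR}. The correction step is the usual formal splitting for equations with a large parameter; cf.\ \cite{Wa}.

\begin{lemma}\label{lem:split}
Let $|I|=\La^{o(1)}$, $a\ge0$, and $A>0$. Let $L=D_t^m+\sum_{j=1}^ma_jD_t^{m-j}$ with $a_j\in\cO(ja)$. After shrinking, $L=L_1\cdots L_h+R$, where $R$ has order less than $m$ and coefficients in $\cO(-A)$, and
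\[
L_i=(D_t-\mu_i)^{m_i}+\sum_{j<m_i}b_{ij}(D_t-\mu_i)^j
\]
with complex valued $\mu_i\in\cO(a)$ and $b_{ij}\in\cO(0)$.
\end{lemma}

\begin{proof}
We use induction on $m$, for all $A$ at once. Note that $D_t$ preserves each class $\cO(\cdot)$. The substitution $D_t\mapsto D_t-a_1/m$ is an automorphism of the ring of differential operators. It preserves the hypothesis, and its inverse preserves the conclusion up to a loss of $ma$ in $A$. So we may assume that $a_1=0$, and that all $a_j$ are settled. If no exponent is positive, in particular if $m=1$, then we are done.

Otherwise $b:=\max_j\|a_j\|_I^{1/j}=\La^{\beta+o(1)}$ with $0<\beta\le a$. Write $L=b^mq(t,D_t/b)$. The coefficients of the monic polynomial $q$ lie in $\cO(0)$, and along a subsequence they converge uniformly to constants. The roots of the limit have sum zero and are not all zero. So the limit is a product of two coprime monic polynomials of positive degree. By the inverse function theorem (see \cite[Lemma 3.2]{PR}), $q=q_1q_2$, where the coefficients of the monic factors are analytic functions of those of $q$. They lie in $\cO(0)$, and the resultant of $q_1$ and $q_2$ is bounded away from zero.

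The error $q(t,D_t/b)-q_1(t,D_t/b)q_2(t,D_t/b)$ is a polynomial in $D_t/b$ of degree less than $m$ with coefficients in $\cO(-\beta)$. Suppose that they lie in $\cO(-k\beta)$, $k\ge1$. Write the symbol of the error as $u_1q_2+q_1u_2$ with $\deg u_i<\deg q_i$. The coefficients of $u_i$ lie in $\cO(-k\beta)$, and replacing $q_i$ by $q_i+u_i$ improves the error to $\cO(-(k+1)\beta)$. After finitely many steps we apply the induction hypothesis, with $A+ma$ in place of $A$, to the operators $b^{\deg q_i}q_i(t,D_t/b)$.
\end{proof}

\section{Proof of Theorem \ref{thm:G}}

\subsection{Piecewise polynomial roots}

\begin{proposition}\label{prop:spline}
For each $\ep\in(0,1)$ there are $N$ and $C$ such that, for each $\xi$, the interval $[0,1]$ can be divided into at most $C\jx^{3\ep}$ intervals $I$ with the following property. Either $|I|\le\jx^{-1}$, or there are real polynomials $\mu_1,\dots,\mu_m$ of degree at most $N$ such that at each $t\in I$:
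\begin{enumerate}
\item $|\mu_j(t)-\la_j(t,\xi)|\le C$, after a permutation of the $\la_j$ which may depend on $t$;
\item $|(\mu_i-\mu_j)^{(k)}|\le C|I|^{-k}(|\mu_i-\mu_j|+1)$ for $1\le k\le m$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $R=\jx$ and fix $N\ge m/\ep$. Divide $[0,1]$ into $\lceil R^\ep\rceil$ equal intervals, and let $H$ be one of them. Let $q(t,\tau)$ be the Taylor polynomial in $t$, of degree $N$, of $p(t,\tau,\xi)$ at a point of $H$. On $H$ the coefficients of $R^{-m}q(t,R\tau)$ and $R^{-m}p(t,R\tau,\xi)$ are bounded and differ by $O(R^{-m})$. The unordered roots of a monic polynomial of degree $m$ are locally $1/m$-H\"older in the coefficients \cite[Section 1.3]{RS}. So on $H$ the roots $\tau_j$ of $q$ can be matched with the $\la_j$ up to a bounded error. In particular $|\Im\tau_j|\le C$ there.

We apply Lemma~\ref{lem:analytic} to the space of polynomials of degree at most $N$ and to $\Omega=\{|t|\le2\}$, where $|\tau_j|\le CR$. Let $\rho(t)=\min\{1,\operatorname{dist}(t,Z(q))\}$. The part of $H$ where $\rho\le1/R$ can be divided into a bounded number of pieces of length at most $1/R$. The rest has a bounded number of components, and $\int dt/\rho\le C\log R$ over it. So it can be divided into at most $CR^\ep\log R$ intervals $I$ with $|I|\le\frac14R^{-\ep}\min_I\rho$.

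On such an interval let $\mu_j$ be the real part of the Taylor polynomial of degree $N$ of $\tau_j$ at an endpoint. By Cauchy's estimates,
\[
\|(\mu_j-\operatorname{Re}\tau_j)^{(k)}\|_I\le CR^{1-\ep N}|I|^{-k}\le C|I|^{-k},\quad0\le k\le m.
\]
Thus $|\mu_j-\tau_j|\le C$, which gives (1), and (2) follows from Lemma~\ref{lem:analytic}(3).
\end{proof}

\subsection{The upper bound}

Suppose that $(L_\si)$ holds, and let $P(t,D_t,\xi)v=0$. Let $I$ be an interval from Proposition~\ref{prop:spline}. If $|I|\le\jx^{-1}$, then $\sum_{j<m}\jx^{-j}|D_t^jv|$ grows on $I$ at most by a bounded factor, by Gronwall's inequality.

Otherwise put $r=\jx^\si/|I|\ge1$. Property (2) implies \eqref{eq:frame}. It also implies that $d_{ij}+r$ varies on $I$ by a bounded factor. Applying $(L_\si)$ to $\psi=\mu_j+\tau$, $|\tau|\le r$, and using property (1) and \eqref{eq:size}, we find that $[P(t,D_t,\xi)]\le C$ on $I$. By Lemma~\ref{lem:energy}(3), $e(v)$ grows on $I$ at most by the factor $e^{Cr|I|}=e^{C\jx^\si}$. Moreover, $e(v)$ and $\sum_{j<m}|D_t^jv|$ agree up to a factor $\jx^C$, since $|\mu_j^{(k)}|\le C\jx^{k+1}$. Multiplying over all intervals we get
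\[
\log M(\xi)\le C\jx^{3\ep}\big(\jx^\si+\log\jx\big).
\]
So the left-hand side of \eqref{eq:growth} is at most $\si(P)$.

\subsection{Extremal data}

In this subsection the lower order terms may depend on $x$. We show that a failure of $(L_\si)$ produces a nonreal root at a suitable scale.

\begin{proposition}\label{prop:crit}
Suppose that $(L_\si)$ fails for some $\si\in(0,1)$. Then there is $\ga\ge\si/(1-\si)$ such that the following holds for each sufficiently small $\ep>0$. Along a sequence $\La\to\infty$ there are intervals $I\subseteq[0,1]$, real polynomials $\psi$ of bounded degree, points $x_0,\xi\in\R^n$, and numbers $r>0$, $c\in\C$ such that:
\begin{enumerate}
\item[(a)] $r+\|\psi\|_I+|\xi|\le C\La^{1+\ga}$, $\ r|I|\ge\La^{\ga-\ep}$, and $0<|c|\le\La^C$.
\item[(b)] The coefficients of $c^{-1}P^\psi(t,x,r\tau,\xi+\La^{\ga-\ep}\eta)$, as a polynomial in $(\tau,\eta)$, lie in $\cO(m\ep)$.
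\item[(c)] For some $\beta>0$ we have, coefficientwise and uniformly for $t\in I$,
\[
c^{-1}P^\psi(t,x_0,r\tau,\xi)=q_t(\tau)+O(\La^{-\beta}),\qquad q_t\to q .
\]
Here $q$ is a fixed monic polynomial with a root $\tau_0$ such that $\Im\tau_0<0$, and $\deg q_t=\deg q$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a degree $N$ for which $(L_\si)$ fails. All $\psi$ below have degree at most $N$.

\emph{Step 1: the exponent $\ga$.}
The symbol $P^\psi$ is a polynomial in $\tau,\xi,\psi,\psi',\dots$ of degree $m$. Let $P^\psi_l$ be its homogeneous part of degree $m-l$, so that $P_0^\psi=p(t,\psi+\tau,\xi)$. Put
\[
A_l(I,\psi,\xi,r):=\sup\{|P_l^\psi(t,x,\tau,\xi)|:t\in I,\ x\in\R^n,\ -r\le\tau\le r\}.
\]
Then $A_0\le C\Pi$. For $\La\ge1$ let $F(\La)$ be the supremum of
\begin{equation}\label{eq:ratio}
r|I|\,\max_{1\le l\le m}(A_l/\Pi)^{1/l}
\end{equation}
over all $(I,\psi,\xi,r)$ with $|\xi|\le\La r|I|$. Both \eqref{eq:ratio} and the constraint are unchanged if $(\psi,\xi,r)$ is multiplied by a positive number.

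Normalize for a moment by $r|I|=1$, and let $S=r+\|\psi\|_I+|\xi|$. Markov's inequality gives $A_l\le CS^m$. If $C_1$ is large and $S>C_1|\xi|$, then $\Pi\asymp S^m$, and \eqref{eq:ratio} is bounded. If $S\le C_1|\xi|$, then $S\le C_1\La$ and $\Pi\ge r^m\ge1$. Thus $F(\La)\le C\La^m$, and
\[
\ga:=\limsup_{\La\to\infty}\frac{\log F(\La)}{\log\La}\le m .
\]
If $\ga<\si/(1-\si)$, then $F(\jx^{1-\si})\le C\jx^\si$. This would give $A_l\le C\Pi$ whenever $r|I|=\jx^\si$, contrary to the choice of $N$. So $\ga\ge\si/(1-\si)>0$.

\emph{Step 2: almost maximizers.}
Choose $\La\to\infty$ and data satisfying the constraint for which \eqref{eq:ratio} equals $\La^{\ga+o(1)}$. Now normalize by $r|I|=\La^\ga$. By Step 1,
\begin{equation}\label{eq:crude}
r+\|\psi\|_I+|\xi|\le C_1|\xi|\le C_1\La^{1+\ga}.
\end{equation}
Let $I'\subseteq I$ with $|I'|=\La^{o(1)}|I|$, let $1\le a\le\La^{1/2}$, and let $|\eta|\le1$. The data $(I',\psi,\xi+\La^\ga\eta,ar)$ compete in the definition of $F(\La')$, where $\La'=2\La|I|/(a|I'|)$, and $F(\La')\le\La^{\ga+o(1)}a^{-\ga}$. Since $\La^\ga\le r$, it follows that
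\begin{equation}\label{eq:max}
A_l(I',\psi,\xi+\La^\ga\eta,ar)\le\La^{o(1)}a^{-l(1+\ga)}\,\Pi(I',\psi,\xi,ar),\quad0\le l\le m.
\end{equation}
Write $\Pi_*=\Pi(I,\psi,\xi,r)\ge1$ and
\[
G_l(t,x,\tau,\eta):=\Pi_*^{-1}P_l^\psi(t,x,r\tau,\xi+\La^\ga\eta).
\]
By \eqref{eq:crude} the coefficients of these polynomials in $(\tau,\eta)$ lie in some class $\cO(A)$. By \eqref{eq:max}, with $I'=I$ and $a=1$, and by Lemma~\ref{lem:shrink}, they lie in $\cO(0)$.

\emph{Step 3: the Newton polygon.}
Write $G_l(t,x_0,\tau,0)=\sum_jg_{jl}(t)\tau^j$, where $j+l\le m$. By the choice of the data we can find $x_0$ so that, along a subsequence, $\|g_{jl}\|_I=\La^{o(1)}$ for some pair $(j,l)$ with $l\ge1$. Shrink $I$ to $I'$ so that all $g_{jl}$ are settled, beginning with this one. Call a pair \emph{active} if its exponent is $0$, and then write $g_{jl}=c_{jl}(1+o(1))$ on $I'$. The other exponents are negative.

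There is an active pair with $l\ge1$. By \eqref{eq:size},
\[
\Pi(I',\psi,\xi,ar)\asymp\Pi_*\sum_j\|g_{j0}\|_{I'}\,a^j .
\]
So \eqref{eq:max} with $a=1$ shows that some pair $(k,0)$ is active. Take $k$ maximal. If $a$ is a sufficiently small positive power of $\La$, then the last sum is at most $\La^{o(1)}a^k$. For an active pair, \eqref{eq:max} now gives $a^j\le\La^{o(1)}a^{k-l(1+\ga)}$, that is, $l(1+\ga)\le k-j$. Therefore
\[
\vartheta:=\max\Big\{\frac l{k-j}:(j,l)\text{ active},\ l\ge1\Big\}
\quad\text{satisfies}\quad0<\vartheta<1 .
\]
The active pairs with $l=\vartheta(k-j)$, including $(k,0)$, form the \emph{edge}.

\emph{Step 4: rescaling.}
Let $z=\pm\La^\ep$, with a sign to be chosen, and
\[
b:=|z|^\vartheta\max|c_{jl}/c_{k0}|^{1/(k-j)}=\La^{\ep\vartheta+o(1)},
\]
where the maximum is over the edge pairs with $l\ge1$. Our final data are
\[
I',\quad\psi/z,\quad x_0,\quad\xi/z,\quad rb/|z|,\quad c:=z^{-m}\Pi_*c_{k0}(\pm b)^k .
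\]
They satisfy (a). By homogeneity, the polynomial in (b) equals
\[
c_{k0}^{-1}(\pm b)^{-k}\sum_lz^lG_l(t,x,\pm b\tau,\pm\eta),
\]
and (b) follows because $1\le b\le|z|$ for large $\La$. For $x=x_0$ and $\eta=0$, the pair $(j,l)$ contributes a coefficient of size $|g_{jl}|\La^{\ep(l-\vartheta(k-j))+o(1)}$. If $\ep$ is small, this is $O(\La^{-\beta})$, for some $\beta>0$, unless the pair is on the edge. Let $q_t$ be the contribution of the edge. Along a subsequence it converges uniformly to
\[
q_\pm(\tau)=\sum_{\text{edge}}(\pm1)^{k-j-l}e_j\tau^j,\qquad
e_j=\lim\frac{c_{jl}|z|^l}{c_{k0}b^{k-j}} .
\]
Here $e_k=1$, and $|e_j|=1$ for some $j<k$. So $q_+$ has a root $\tau_1\ne0$. On the edge $k-j-l=(1-\vartheta)(k-j)$. Hence $\tau_1e^{i\pi(1-\vartheta)h}$, $h\in\Z$, is a root of $q_+$ for even $h$ and of $q_-$ for odd $h$. Since $0<\pi(1-\vartheta)<\pi$, one of these numbers has negative imaginary part. Choosing the sign accordingly, we get (c).
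\end{proof}

\subsection{The lower bound}

Let $P$ be independent of $x$ and $0<\si<\si(P)$. Take the data of Proposition~\ref{prop:crit} with $\ep<\ga$, and put $K=r|I|\ge\La^{\ga-\ep}$. The increasing affine change of time which maps $I$ to $[0,1]$ turns $|I|^mP(t,D_t+\psi,\xi)$ into a monic operator $L$. By (a), Lemma~\ref{lem:split} applies with $a=1+\ga$; the number $A$ will be chosen below. After further shrinking, all $\mu_i$ and $\Im\mu_i$ are settled. In particular $|\mu_i^{(k)}|\le\La^{o(1)}(|\mu_i|+1)$.

Fix a point of the remaining interval. For bounded $\tau$, the symbol of $L$ at this point satisfies
\[
L(K\tau)=\prod_i(K\tau-\mu_i)^{m_i}+o\Big(\prod_i(K+|\mu_i|)^{m_i}\Big).
\]
Indeed, in each of the other terms of the product $L_1\cdots L_h$ at least one factor $K+|\mu_i|$ is replaced by $\La^{o(1)}$, and $R$ contributes $O(K^{m-1})$. Divide by $\prod_i(K+|\mu_i|)^{m_i}$ and pass to a subsequence. The limit is a product of nonzero polynomials of degree at most one, and by (c) it is a multiple of $q$. Hence $\mu_i/K\to\tau_0$ for some $i$. So the number $g:=\max_i(-\Im\mu_i)$, taken at our point, satisfies $g\ge K/C$.

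For a solution of $Lv=0$ let $U$ be the vector with the components
\[
(D_t-\mu_i)^jL_{i+1}\cdots L_hv,\quad1\le i\le h,\ 0\le j<m_i .
\]
It arises from $(v,\dots,D_t^{m-1}v)$ by a unipotent triangular matrix. This matrix and its inverse are bounded by a power of $\La$ that does not depend on $A$. So, for large $A$, the equation $Lv=0$ is equivalent to
\[
U'=i(\Delta+B)U,\qquad\|B\|\le\La^{o(1)},
\]
where $\Delta$ is diagonal with entries $\mu_i$.

Along a subsequence, each $-\Im\mu_i/g$ converges uniformly to a constant in $[-\infty,1]$. Write $U=(U_+,U_-)$, where $U_+$ collects the components for which the limit is $1$. Choose $\delta\in(0,1/3)$ so that the other limits are less than $1-3\delta$. For large $\La$, the function $H=|U_+|^2-|U_-|^2$ satisfies
\[
H'\ge2(1-2\delta)gH+2(\delta g-\|B\|)|U|^2\ge2(1-2\delta)gH .
\]
Start with $U_-=0$ and $|U_+|=1$ at the left endpoint. Since the interval has length $\La^{o(1)}$, we get $\log|U|\ge\La^{\ga-\ep+o(1)}$ at the right endpoint. Returning to the original time and multiplying by $e^{i\int\psi}$ gives a solution of $P(t,D_t,\xi)v=0$. By (a), this changes the norms of jets at most by powers of $\La$. Thus
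\[
\log M(\xi)\ge\La^{\ga-\ep+o(1)},\qquad|\xi|\le C\La^{1+\ga}.
\]
In particular $|\xi|\to\infty$. Letting $\ep\to0$, we see that the left-hand side of \eqref{eq:growth} is at least $\ga/(1+\ga)\ge\si$. This proves \eqref{eq:growth}.

\subsection{End of the proof}

If $1/s>\si(P)$, then \eqref{eq:growth} and Duhamel's formula give well-posedness in $G^s$. Conversely, let $P$ be well posed in $G^s$. By the closed graph theorem there is $a$ such that the solution with zero Cauchy data satisfies
\[
\|u\|_{C^{m-1}([0,1],L^2)}\le C\sup_t\|e^{a|\xi|^{1/s}}\hat f(t,\cdot)\|_{L^2}.
\]
Concentrating $\hat f$ near a given $\xi$, we obtain $\|v\|_{C^{m-1}}\le Ce^{a|\xi|^{1/s}}\|P(t,D_t,\xi)v\|_{C^0}$ for all $v$ with zero Cauchy data. Apply this to a homogeneous solution with unit data at $t'$, multiplied by a cutoff that rises from $0$ to $1$ on $[t',t'+\jx^{-1}]$. On intervals of length $\jx^{-1}$ solutions grow at most by a factor $\jx^C$. Hence $M(\xi)\le\jx^Ce^{a|\xi|^{1/s}}$, and $\si(P)\le1/s$. \qed

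\section{Proof of Theorem \ref{thm:C}}

Clearly (2) implies (5). We show that (1) and (4) imply (5), that (5) implies (2), (3), and (1), and that (3) implies (4).

\subsection{Necessity}

We prove that well-posedness in $H^\infty$ implies $\si(P)=0$. Analyticity is not needed for this. Since $\si(P_{[x]})\le\si(P)$, and since the argument also applies to $P_{[x]}$, it follows that each of (1) and (4) implies (5).

If $P$ is well posed, there are $j$ and $C$ such that
\begin{equation}\label{eq:apriori}
\sup|u|\le C\|Pu\|_{H^j((0,t_0)\times\R^n)}
\end{equation}
for all $t_0\in(0,1]$ and all $u\in C^\infty([0,t_0],H^\infty)$ that vanish near $t=0$. For $t_0=1$ this is the closed graph theorem. In general, extend $Pu$ by zero to $t<0$ and by Seeley's extension operator to $t>t_0$, solve, and use uniqueness on $[0,t_0]$.

Suppose that $\si(P)>0$. Take the data of Proposition~\ref{prop:crit} with $(m+1)\ep<\ga/2$. Let $t_0$ be the right endpoint of $I$, and let $\tau_*$ be a root of $q_{t_0}$ that tends to $\tau_0$. We use the coordinates
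\[
t=t_0+y_0/r,\quad x=x_0+\La^{-\ga/2}y,\qquad-\ell\le y_0\le0,\quad|y|\le1,
\]
where $\ell=(\log\La)^2$; then $t\in I$ for large $\La$. Conjugate $c^{-1}P$ by
\[
\Psi:=\exp i\Big(\int_{t_0}^t\psi+x\cdot\xi+\tau_*y_0\Big).
\]
The result is obtained from the polynomial in (b) by substituting $\tau=D_{y_0}+\tau_*$ and $\eta=\La^{\ep-\ga/2}D_y$. By (a), (b), and (c), it equals $T_0+T_1$, where $T_0=q_{t_0}(D_{y_0}+\tau_*)$ and where the coefficients of $T_1$ and all their derivatives are $O(\La^{-\beta})$, for a smaller $\beta>0$.

Up to a factor tending to $1$, $T_0$ is a product of operators $D_{y_0}-\theta$ with bounded $\theta\in\C$. Each of them has the right inverse $f\mapsto i\int^{y_0}e^{i\theta(y_0-y')}f(y')\,dy'$, where we integrate from $-\ell$ if $\Im\theta\ge0$ and from $0$ otherwise. The kernel is bounded by $1$. So $T_0$ has a right inverse $S$ of norm $O(\ell^m)$ on each space $C^k$, and $S$ preserves supports in $y$.

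Let $\chi(y)$ be smooth with support in $|y|<1$ and $\chi(0)=1$. Then $T_0\chi=0$. For fixed $N$, the function $w=\sum_{k=0}^N(-ST_1)^k\chi$ satisfies, in each $C^k$-norm,
\[
w=\chi+o(1),\qquad(T_0+T_1)w=T_1(-ST_1)^N\chi=O(\La^{-\beta N}).
\]
Let $u$ be the product of $\Psi w$ and a cutoff that rises from $0$ to $1$ on $-\ell+1\le y_0\le-\ell+2$. We have $|\Psi|\le1$, and $|\Psi|\le e^{-\ell/C}$ where the cutoff varies. Hence $|u(t_0,x_0)|\to1$, while by (a)
\[
\|Pu\|_{H^j((0,t_0)\times\R^n)}=O\big(\La^{C_j}(\La^{-\beta N}+e^{-\ell/C})\big)
\]
with $C_j$ independent of $N$. For large $N$ this contradicts \eqref{eq:apriori}.

\subsection{Removing the loss; proof of (2) and (3)}

Assume (5). It provides estimates with a loss of $\jx^\ep$, and we use the analyticity of $p$ to remove this loss. By \emph{definable} we mean globally subanalytic. We use three standard facts \cite{DM}. Definable sets are closed under first order constructions. Definable choice functions exist. A definable function of one variable has a convergent Puiseux expansion on either side of each point and at infinity.

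Let $\cD$ be the finite dimensional space of operators $Q(D_t,D_x)$ with constant coefficients and of order at most $m$. We regard $P$ as a map $(t,x)\mapsto P(t,x)\in\cD$.

\begin{lemma}\label{lem:loss}
Let $\mathcal T\subseteq[0,1]\times[1,\infty)\times\cD^*$ be definable. Suppose that for all $x$ and $\ep>0$ we have $|\ell(P(t,x))|\le C_{x,\ep}R^\ep$ for $(t,R,\ell)\in\mathcal T$. Then $|\ell(\p_x^\alpha P(t,x))|\le C_\alpha$ for all $\alpha$, all $x$, and all $(t,R,\ell)\in\mathcal T$.
\end{lemma}

\begin{proof}
We may assume that $\mathcal T$ contains all points $(t,1,0)$. Let $V_t$ be the space of all $Q\in\cD$ for which $\ell(Q)$ is bounded on the fiber $\mathcal T_t$. A definable function that is $O(R^\ep)$ for every $\ep>0$ is bounded at infinity. So $P(t,x)\in V_t$ for all $x$, and therefore $\p_x^\alpha P(t,x)\in V_t$.

The restrictions $\ell|_{V_t}$, for $(R,\ell)\in\mathcal T_t$, form a bounded set. Choose among them a basis of their span whose determinant is maximal up to a factor $2$. By Cramer's rule we obtain $(R_i,\ell_i)\in\mathcal T_t$, $1\le i\le\dim\cD$, with repetitions if necessary, such that
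\[
|\ell(Q)|\le2\sum_i|\ell_i(Q)|\quad\text{for all }Q\in V_t,\ (R,\ell)\in\mathcal T_t .
\]
We may take $(R_i,\ell_i)$ definable in $t$. It remains to bound $\ell_i(\p_x^\alpha P(t,x))$ on a one-sided punctured neighborhood of a given $t_0$. There are positive integers $h$ and $k$ such that, for $t=t_0\pm y^h$ and small $y>0$, we have $R_i\le y^{-k}$ and $y^k\ell_i$ extends analytically to $y=0$. The function $g(y,x)=y^k\ell_i(P(t,x))$ is smooth with bounded derivatives. By hypothesis it is $O(y^{k-1/2})$ for each $x$. So $\p_y^jg(0,\cdot)=0$ for $j<k$, and Taylor's formula gives $|\p_x^\alpha g|\le C_\alpha y^k$.
\end{proof}

For fixed $N$ apply the lemma to $R=\jx$ and $\ell(Q)=Q^\psi(t,0,\xi)/\Pi(I,\psi,\xi,1/|I|)$, where $t\in I$. Condition $(L_\ep)$ for $P_{[x]}$ gives the bound $C_{x,\ep}R^{m\ep}$. This proves (2).

Call $(\zeta,r)$ \emph{admissible} for $(t,\xi)$ if
\[
\rho(t,\zeta)^{-1}+|\xi-\zeta|\le r<\infty .
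\]
Then the ordered roots $\mu_j=\la_j(\cdot,\zeta)$ extend holomorphically to the disk of radius $1/r$ about $t$, where $|\mu_j|\le C|\zeta|\le C\jx r$. By Lemma~\ref{lem:analytic} they satisfy \eqref{eq:frame} at $t$ with a uniform constant. So each admissible pair defines quantities $e(v)$ and $[Q]$ as in Subsection~\ref{ss:energy}. For $Q\in\cD$ put
\[
[Q]_{t,\xi}:=\sup_{(\zeta,r)\text{ admissible}}[Q(D_t,\xi)],\qquad
[Q]_t:=\sup_\xi\,[Q]_{t,\xi}.
\]
We claim that
\begin{equation}\label{eq:key}
[\p_x^\alpha P(t,x)]_t\le C_\alpha\quad\text{for all }\alpha,\ t,\ x.
\end{equation}
Fix $x$ and $\ep$, and put $R=\jx$. Let $I\subseteq[0,1]$ be an interval of length $R^{-\ep}/(2r)$ containing $t$. Let $\psi$ be the Taylor polynomial of $\mu_j$ at $t$, of degree $N\ge\max\{m,1/\ep\}$. By Cauchy's estimates $\|\psi-\mu_j\|_I\le Cr$. By \eqref{eq:lip} and Lemma~\ref{lem:analytic}(3), $\|\psi-\la_i(\cdot,\xi)\|_I\le C(d_{ij}(t)+r)$. For $|\tau|\le r$, condition $(L_\ep)$ for $P_{[x]}$ and the polynomial $\psi+\tau$ now gives
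\[
|P^{\mu_j}(t,x,\tau,\xi)|=|P^{\psi+\tau}(t,x,0,\xi)|\le C_{x,\ep}R^{2m\ep}\pi_j(t).
\]
The functionals $Q\mapsto Q^{\mu_j}(t,\tau,\xi)/\pi_j(t)$ form a definable family. So Lemma~\ref{lem:loss} yields \eqref{eq:key}.

Take $\zeta=\xi$ and $r=1/\rho(t,\xi)$. By \eqref{eq:key} and Lemma~\ref{lem:energy},
\[
|(P(t,x,D_t,\xi)-X_1\cdots X_m)v|\le C\sum_{|J|<m}r^{m-|J|}|X_Jv|
\]
at $t$, for all $v$. By the Hahn--Banach theorem this is (3).

\subsection{A weight that is Lipschitz in the frequency}

Weights such as $1/\rho$ are familiar from \cite{CJS} and \cite{W10}. They may depend discontinuously on $\xi$, which is an obstacle when the coefficients depend on $x$. We use instead
\[
W(t,\xi):=\inf_\zeta\big(\rho(t,\zeta)^{-1}+|\xi-\zeta|\big).
\]
This function is $1$-Lipschitz in $\xi$. Also, $1/W$ is $1$-Lipschitz in $t$, because $\rho$ is. The choice $\zeta=0$ shows that $1\le W\le C\jx$. The choice $\zeta=\xi$ and Lemma~\ref{lem:analytic}(1) show that $\{t:W(t,\xi)>a\}$ has measure at most $C/a$. Hence, for each interval $I\subseteq[0,1]$ and $a>0$,
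\begin{equation}\label{eq:weak}
\int_I\min\{W,a\}\,dt\le\int_0^a\min\{|I|,C/b\}\,db\le C\log(1+|I|a).
\end{equation}
Let $t_*$ be the left endpoint of $I$, and put $\Phi(t,\xi)=\int_{t_*}^tW(t',\xi)\,dt'$. The difference $|W(t,\xi+\eta)-W(t,\xi)|$ is bounded both by $|\eta|$ and by the larger of the two values. So \eqref{eq:weak} gives, for $t\in I$,
\begin{equation}\label{eq:Phi}
\Phi(t,\xi)\le C\log\jx,\qquad
|\Phi(t,\xi+\eta)-\Phi(t,\xi)|\le C\log(1+|I||\eta|).
\end{equation}

\begin{lemma}\label{lem:ode}
Let $P_{[0]}(t,D_t,\xi)v=f$ on $I$, with zero Cauchy data at $t_*$. For $t\in I$ and $Q\in\cD$ of order less than $m$,
\[
|Q(D_t,\xi)v(t)|\le C[Q]_{t,\xi}\,W(t,\xi)\int_{t_*}^te^{C_2(\Phi(t,\xi)-\Phi(t',\xi))}|f(t')|\,dt' .
\]
In particular, $|D_t^jv(t)|\le\jx^C\int_{t_*}^t|f|$ for $j<m$. The constants do not depend on $I$.
\end{lemma}

\begin{proof}
Let $(\zeta,r)$ and $(\zeta',r')$ be admissible for $(t,\xi)$, with $r\asymp r'$. We first show that their energies at $t$ are comparable. By \eqref{eq:lip}, $g_j=\la_j(\cdot,\zeta)-\la_j(\cdot,\zeta')$ is bounded by $Cr$ on $[0,1]$. Lemma~\ref{lem:analytic}(2) and Lemma~\ref{lem:montel}, on the disk of radius $1/\max\{r,r'\}$ about $t$, give $|g_j^{(k)}(t)|\le Cr^{k+1}$. Now $X_j'=X_j+g_j$ and $X_j\circ g=gX_j+D_tg$. So $X_J'$ is a combination of the $X_{J'}$, where $J'$ is a subword of $J$, with coefficients $O(r^{|J|-|J'|})$. The comparability follows.

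Put $t_0=t_*$, $W_i=W(t_i,\xi)$, and $t_{i+1}=t_i+1/(4W_i)$, until $I$ is exhausted. Choose $\zeta_i$ with $\rho(t_i,\zeta_i)^{-1}+|\xi-\zeta_i|\le2W_i$. On $[t_i,t_{i+1}]\cap I$ we have $\rho(t,\zeta_i)\ge\rho(t_i,\zeta_i)/2$ and $\frac45W_i\le W\le\frac43W_i$. Thus $(\zeta_i,4W_i)$ is admissible there. By \eqref{eq:key} and Lemma~\ref{lem:energy}(3), its energy satisfies $e'\le CWe+C|f|$. At each $t_i$ the energy changes by a bounded factor, and $\Phi$ increases by at least $1/5$ from $t_i$ to $t_{i+1}$. Therefore
\[
e(t)\le C\int_{t_*}^te^{C_2(\Phi(t,\xi)-\Phi(t',\xi))}|f(t')|\,dt',
\]
and Lemma~\ref{lem:energy}(2) gives the first assertion. The second follows from \eqref{eq:Phi} and from $[D_t^j]_{t,\xi}\le C\jx^m$, which holds by Cauchy's estimates.
\end{proof}

\subsection{Proof of (1)}

We still assume (5). Write $P=P_{[0]}+B$, so that $B$ has order less than $m$. Let $S$ be the solution operator of $P_{[0]}$ on $I$ with zero Cauchy data at $t_*$. By Lemma~\ref{lem:ode}, it maps $L^2(I,H^\infty)$ to $C^{m-1}(I,H^\infty)$. For $u=Sg$ the equation $Pu=f$ reads $g+BSg=f$. We use the norms
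\[
\|g\|_\omega:=\|\omega\hat g\|_{L^2(I\times\R^n)},\qquad
\omega:=W^{-1/2}e^{-\kappa\Phi}(1+\delta|\xi|)^k,
\]
where $\kappa>C_2$, $\delta>0$, and $k\ge0$.

Fix $t$. On the space of all $Q\in\cD$ of order less than $m$ with $[Q]_t<\infty$, the function $[\cdot]_t$ is a norm, as one sees by taking $\zeta=0$. Choose an Auerbach basis $Q_i$, that is, a basis of unit vectors whose coordinate functionals have norm one. By \eqref{eq:key},
\[
B(t,x)=\sum_ic_i(x)Q_i,\qquad|\p^\alpha c_i|\le C_\alpha,
\]
with $C_\alpha$ independent of $t$. By Lemma~\ref{lem:ode}, the Fourier transform of $Q_iSg$ at time $t$ is bounded by $Ch(t,\xi)$, where
\[
h(t,\xi):=W(t,\xi)\int_{t_*}^te^{C_2(\Phi(t,\xi)-\Phi(t',\xi))}|\hat g(t',\xi)|\,dt' .
\]
For fixed $\xi$ we take $\Phi$ as the variable of integration. Young's inequality then gives
\begin{equation}\label{eq:young}
\|\omega h\|_{L^2(I\times\R^n)}\le(\kappa-C_2)^{-1}\|g\|_\omega .
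\end{equation}

It remains to estimate multiplication by $c_i$. By \eqref{eq:Phi}, $\omega(t,\xi+\eta)\le\Gamma(|\eta|)\,\omega(t,\xi)$, where
\[
\Gamma(a):=(1+a)^{1/2}(1+|I|a)^{C\kappa}(1+\delta a)^k .
\]
Let $\Delta_z$ be the Fourier projection onto the unit cube centered at $z\in\Z^n$. In $\Delta_{z'+z}\,c_i\,\Delta_{z'}$ we may replace $c_i$ by $\chi(D_x-z)c_i$, for a fixed $\chi\in C_c^\infty$. So the $L^2$-norm of this operator is at most $\epsilon_z$, for a rapidly decreasing positive sequence $(\epsilon_z)$ that depends only on the $C_\alpha$. By Schur's test, multiplication by $c_i$ has norm at most
\[
\Sigma:=\sum_{z\in\Z^n}\epsilon_z\,\Gamma(|z|+\sqrt n)
\]
with respect to the weight $\omega(t,\cdot)$. Thus $\|\omega\,\widehat{BSg}\|_{L^2_\xi}\le C_3\Sigma\|\omega h\|_{L^2_\xi}$ for each $t$, and by \eqref{eq:young}
\[
\|BSg\|_\omega\le C_3\,\Sigma\,(\kappa-C_2)^{-1}\|g\|_\omega,
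\]
where $C_3$ is independent of $\kappa$, $I$, $\delta$, and $k$.

Let $\Sigma_0=\sum_z\epsilon_z(1+|z|+\sqrt n)^{1/2}$, and fix $\kappa=C_2+4C_3\Sigma_0$. By dominated convergence there is $\theta>0$ such that $\Sigma<2\Sigma_0$ for $|I|\le\theta$ and $\delta=0$. For each $k$ we then find $\delta>0$ such that still $\Sigma\le2\Sigma_0$. So $BS$ has norm at most $1/2$ for a sequence of norms which, by \eqref{eq:Phi}, defines the topology of $L^2(I,H^\infty)$. Hence $1+BS$ is bijective on this space whenever $|I|\le\theta$.

This gives existence and uniqueness for zero Cauchy data on every interval of length at most $\theta$. The equation shows that $u$ is smooth in $t$ if $f$ is. General data are removed by subtracting a polynomial in $t$. Finitely many steps prove (1).

\subsection{Proof that (3) implies (4)}

Fix $x$. By (3) and Lemma~\ref{lem:energy}(1), $[P(t,x,D_t,\xi)]\le C$ for all admissible pairs with $\zeta=\xi$. The same bound is trivial for admissible pairs with $\zeta=0$, since then $\mu_j=0$ and $r\ge\jx$. Restrict the infimum in the definition of $W$ to $\zeta\in\{0,\xi\}$. Then $1/W$ is still $1$-Lipschitz in $t$, $W\le C\jx$, and \eqref{eq:weak} remains true. So the proof of Lemma~\ref{lem:ode} applies to $P_{[x]}$ and gives
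\[
|D_t^jv(t)|\le\jx^C\int_0^t|P_{[x]}(t',D_t,\xi)v|\,dt',\quad j<m,
\]
for all $v$ with zero Cauchy data. By Fourier transformation, $P_{[x]}$ is well posed in $H^\infty$. Theorem~\ref{thm:C} is proved. \qed

\end{document}
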